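# Spectral polytopes tile by a lattice, with multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a polytope in $\mathbb R^d$, not necessarily convex or connected, carries a family of orthogonal exponentials of positive density exactly when its translates along some lattice cover almost every point equally often. The same holds for piecewise smooth domains whose Gaussian curvature is almost everywhere non-zero. For these sets the implication from spectrum to tiling in Fuglede's conjecture therefore holds in every dimension, once multiplicity is allowed.

## Introduction and statement of results

Let $\Omega\subset\mathbb R^d$ be bounded, measurable and of positive measure. Call $\Lambda\subset\mathbb R^d$ *orthogonal* if the functions $e^{2\pi i\lambda\cdot x}$, $\lambda\in\Lambda$, are mutually orthogonal in $L^2(\Omega)$, and a *spectrum* if they are also complete.

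**Conjecture A** [Fug]. *$\Omega$ has a spectrum if and only if it tiles $\mathbb R^d$ by translations.*

Iosevich, Katz and Tao [IKT] confirmed this for smooth symmetric convex bodies, and Lev and Matolcsi [LM] for all convex bodies. Without convexity it is false. Finite unions of cubes that have a spectrum and do not tile were found for $d\ge5$ in [T], for $d\ge3$ in [KM], and for $d=2$ in [Zh].

The argument of [IKT] uses only that a spectrum is orthogonal and has *positive density*, which for us means
$$\limsup_{R\to\infty}\ \sup_x\ R^{-d}\,\#(\Lambda\cap B(x,R))>0 .$$
We ask what these two properties say about $\Omega$. Say that $\Omega$ *multi-tiles by a lattice* if $\sum_{l\in L}\chi_\Omega(x-l)$ is almost everywhere constant for some lattice $L$.

**Conjecture B.** *$\Omega$ has an orthogonal set of positive density if and only if it multi-tiles by a lattice.*

We do not settle this for all measurable sets. We prove it for flat boundaries and for curved ones. A *polytope* is any finite union of $d$-dimensional simplices with disjoint interiors.

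**Theorem 0.1.** *Conjecture B holds in each of the following cases.*

*(a) $\Omega$ is a polytope in $\mathbb R^d$, $d\ge1$.*

*(b) $\Omega$ is a bounded Lipschitz open set in $\mathbb R^d$, $d\geq 2$, whose boundary is a finite union of compact pieces of $C^2$ hypersurfaces, with Gaussian curvature non-zero almost everywhere.*

*In particular, a set of either kind that has a spectrum multi-tiles by a lattice.*

By the counterexamples above, the multiplicity cannot be removed in (a). For bounded spectral sets on the line, lattice multi-tiling follows from the periodicity of spectra [BM], [IK]. In higher dimensions spectra need not be periodic. There, to our knowledge, the strongest conclusions for general spectral polytopes were the weak tiling of [LM] and the theorem of Lev and Liu [LL], extending [KP], that such a polytope can be cut up and rearranged by translations into a cube. Lattice multi-tiling is strictly stronger than the latter property, as a generic union of two intervals shows. By [GL] or [Kol], it also gives a Riesz basis of exponentials with periodic frequencies.

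Put
$$F(\xi)=\int_\Omega e^{2\pi i x\cdot\xi}\,dx,\qquad \xi\in\mathbb C^d. \tag{0.1}$$
A set is orthogonal when $F$ vanishes on its non-zero differences, and $\Omega$ multi-tiles by $L$ when $F$ vanishes on the dual lattice minus the origin. One direction of the theorem is thus immediate. For the other we must find a lattice $K$ with $F=0$ on $K\setminus\{0\}$.

Let $\Omega$ be a polytope. Let $\mathcal V$ be the set of vertices of its simplices, $\mathcal E$ the set of their non-zero differences, and $\Gamma\cong\mathbb Z^r$ the group generated by $\mathcal V$. We work in the algebraic torus $T=\operatorname{Hom}(\Gamma,\mathbb C^*)\subset\mathbb P^r$, with characters $z^\gamma=z(\gamma)$. Its Lie algebra $\operatorname{Hom}(\Gamma,\mathbb C)$ contains $\mathbb C^d$. We write $\gamma\cdot u$ for $u(\gamma)$, and $E$ for the exponential map, $E(u)^\gamma=e^{2\pi i\gamma\cdot u}$. For a subspace $U\subset\mathbb R^d$, let $T_U$ be the subtorus on which $\Gamma\cap U^\perp$ is trivial.

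The Fourier transform of a simplex is a constant times the divided difference of $\exp$ at the nodes $2\pi i\,p\cdot\xi$, where $p$ runs over its vertices. Hence for every $U$ there are polynomials $c_p$ with
$$q_U(\xi)F(\xi)=P_U(\xi,E(\xi))\quad(\xi\in U_{\mathbb C}),\qquad P_U(\xi,z)=\sum_{p\in\mathcal V}c_p(\xi)z^p, \tag{0.2}$$
where $q_U$ is a product of forms $w\cdot\xi$ with $w\in\mathcal E\setminus U^\perp$. Set
$$\mathcal Z_U=\{z\in T_U: P_U(\xi,z)=0\text{ for all }\xi\in U\}. \tag{0.3}$$

**Definition.** Fix $U$. A variety $Y\subset T$ is *orthogonal* if $YY^{-1}\subset\mathcal Z_U$. For a subtorus $S\subset T_U$, an irreducible orthogonal variety $Y$ is *$S$-rigid* if its image $Y/S$ in $T/S$ satisfies
$$\dim (Y/S)+\dim\big(U/(U\cap\operatorname{Lie}S)\big)\le\dim (T_U/S). \tag{0.4}$$
It is *flexible at* $k\in U$ if it is not $S$-rigid for any $S\supset E(\mathbb Rk)$ on which some character $w\in\mathcal E\setminus U^\perp$ is trivial.

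Part (a) of Theorem 0.1 is the combination of two propositions.

**Proposition 0.2.** *Let the polytope $\Omega$ have an orthogonal set of positive density. Then there is a lattice $K$ such that for every non-zero $k\in K$ one can find a subspace $U\ni k$, a subtorus $H\subset T_U$, and irreducible varieties $Y_n\subset T_U$ containing $1$, with the following properties.*

*(i) The closure of $E(\mathbb Zk)$ is connected and lies in $H$, and $\operatorname{Lie}H+U_{\mathbb C}=\operatorname{Lie}T_U$.*

*(ii) Each $Y_n$ is orthogonal and flexible at $k$.*

*(iii) The closures of the $Y_n$ in $\mathbb P^r$ have a common dimension and degree, and converge to an $H$-invariant cycle.*

**Proposition 0.3.** *If $k\neq0$ and (i)–(iii) hold, then $F(k)=0$.*

The unit square shows two of the difficulties. The set $\Lambda=\{(m+a_n,n):m,n\in\mathbb Z\}$ is a spectrum for arbitrary real $a_n$. For generic $a_n$ the set $\Lambda-\Lambda$ contains no lattice, so $K$ cannot simply be extracted from $\Lambda$. Also, $K$ meets a line on which $q_{\mathbb R^2}$ vanishes. There the equation for a smaller $U$ is needed, and one lattice must serve all the relevant $U$ at once.

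The description of zeros of exponential sums through varieties in a torus is familiar from [Zil] and [KS]. Ax's theorem is applied to such sums in [Zil], and tropical geometry in [Gal]; Lemma 1.3 below is a form of the transversality used in the latter. Degeneration by Chow forms comes from [KSZ]. In part (b) we use the diffraction measure, as [LM] does. Related obstructions for Riesz bases were recently found in [O] and [W].

**Notation.** Lattices have full rank. Varieties are Zariski closed and may be reducible. The maximal compact subgroup of a torus $T'$ is $T'_{\rm c}$. The tangent space $\tau_Y(y)$ is regarded as a subspace of the Lie algebra. We write $a\gtrsim b$ if $a\ge cb$ with $c>0$ independent of the large parameter $R$.

## Proof of Proposition 0.2

We shall use the following remark several times. Let $X$ be a subvariety of a torus $T'$, and $\mathcal L$ a subspace of the real Lie algebra of $T'_{\rm c}$. Call $X$ *transverse* at a smooth point $x$ if $\tau_X(x)+\mathcal L_{\mathbb C}=\operatorname{Lie}T'$. Then:

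**(S)** *If no irreducible component of $X$ is transverse at any of its smooth points, then $(X\cap T'_{\rm c})\exp(\mathcal L)$ is a null set in $T'_{\rm c}$.*

Indeed, by Whitney's condition (a), no stratum of a Whitney stratification of $X$ is transverse anywhere. Divide the intersection of each stratum with $T'_{\rm c}$ into real manifolds and apply Sard's theorem.

### Stationary orthogonal sets

Since $F(0)\ne0$, orthogonal sets are uniformly separated. The pairs $(\Lambda,t)$, with $\Lambda$ orthogonal (possibly empty) and $t\in T_{\rm c}$, therefore form a compact metrizable space under local convergence. The group $\mathbb R^d$ acts by $(\Lambda,t)\mapsto(\Lambda-a,tE(a))$. Each $\lambda\in\Lambda$ has a *mark* $y(\lambda)=tE(\lambda)$, which travels with it under this action.

A *process* is an invariant probability measure for which $\Lambda\neq\emptyset$ almost surely. One exists. Average the translates of the given set over large balls where its density is bounded below, take a weak limit, and condition on $\Lambda\ne\emptyset$.

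Given a process and a Borel set $\mathcal A$, keep those $\lambda$ for which $(\Lambda-\lambda,y(\lambda))\in\mathcal A$. If some point is kept with positive probability, conditioning on this gives a new process, called a *thinning*.

A *$U$-fiber* is a set $\Lambda\cap(\lambda+U)$ with $\lambda\in\Lambda$. The subspace $U$ is *exact* if there is $c>0$ such that, almost surely, $\operatorname{dist}(\lambda-\lambda',U)$ is either $0$ or at least $c$ for all $\lambda,\lambda'\in\Lambda$. Both $\{0\}$ and $\mathbb R^d$ are exact, and exactness passes to thinnings.

**Lemma 1.1.** *(i) If $U$ is exact, then almost surely every $U$-fiber has positive lower density in its coset.*

*(ii) If $U_1$ and $U_2$ are exact, then $U_1+U_2$ is exact for some thinning.*

*Proof.* (i) Cover $\mathbb R^d$ by countably many balls $B$ of radius $c/3$. Apply the pointwise ergodic theorem to the action of $U$. For almost every $\Lambda$ meeting $B$, the set of $u\in U$ such that $\Lambda$ meets $B+u$ has positive density. All points of $\Lambda\cap(B+U)$ lie in one fiber.

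(ii) Put $U=U_1+U_2$. Let $\Lambda_\delta$ consist of the points whose $U_2$-fiber has at least $\delta R^{\dim U_2}$ points within distance $R$, for all $R\ge1$. By (i), each $\lambda$ lies in $\Lambda_\delta$ for some rational $\delta>0$, and its $U_1$-fiber in $\Lambda_\delta$ has positive lower density. Within $B(\lambda,R)$ this fiber meets $\gtrsim R^{\dim U_1-\dim (U_1\cap U_2)}$ cosets of $U_2$. Hence every $U$-fiber has positive lower density.

By separation, the $U$-fibers of lower density at least $\delta$ form a locally finite subset of $\mathbb R^d/U$. Keep those with no other such fiber within distance $c$. For small $\delta$ and $c$ this is the required thinning. $\square$

Consider the finitely many subspaces $W$ that are intersections of hyperplanes $w^\perp$, $w\in\mathcal E$, including $W=\mathbb R^d$. Choose a process, and exact subspaces $W^\flat\subset W$, so that $\sum_W\dim W^\flat$ is as large as possible. This process is now fixed. By Lemma 1.1(ii) and maximality,
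$$\text{a subspace of $W$ that is exact for some thinning lies in $W^\flat$.}\tag{1.1}$$

Let $\mathcal W$ be the family of non-zero $W^\flat$; it contains $\mathbb R^d$. For $k\ne0$, let $U(k)$ be a member of $\mathcal W$ of least dimension that contains $k$.

Suppose that $U=U(k)=W^\flat$ and $w\in\mathcal E\setminus U^\perp$. By (1.1), $(W\cap w^\perp)^\flat$ is contained in $U\cap w^\perp$, so it cannot contain $k$. Using (1.1) again,
$$\text{no subspace $U_1$ with $k\in U_1\subset U\cap w^\perp$ is exact for any thinning.}\tag{1.2}$$

### The variety of a fiber

Fix a finite set $\mathcal M\subset\Gamma$ containing $0$, $\pm\mathcal V$, and generators of each $\Gamma\cap U^\perp$, $U\in\mathcal W$. Let $Y_U(\lambda)$ be the common zero set of those Laurent polynomials with exponents in $\mathcal M$ that vanish at all marks of the $U$-fiber of $\lambda$.

**Lemma 1.2.** *Almost surely the following holds for all $U\in\mathcal W$ and $\lambda\in\Lambda$. The variety $Y_U(\lambda)$ is orthogonal, and each of its components through $y(\lambda)$ is flexible at every $k$ with $U(k)=U$.*

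*Proof.* Let $P^{(s)}$ be the part of $P_U$ of degree $s$ in $\xi$. We show, by downward induction on $s$, that $P^{(s)}(\cdot\,,E(\lambda-\lambda'))=0$ for all $\lambda,\lambda'$ in a common fiber.

Take $u$ in a fixed countable dense subset of $U\setminus\{0\}$. By Poincaré recurrence there are integers $n_i\to\infty$ and points $\lambda_i\in\Lambda$ with $\lambda_i-n_iu\to\lambda$ and $y(\lambda_i)\to y(\lambda)$. By exactness, $\lambda_i$ eventually lies in the fiber of $\lambda$. Then (0.2) gives
$$P_U\big(\lambda_i-\lambda',E(\lambda_i-\lambda')\big)=0 .$$
The terms of degree above $s$ vanish by induction. Dividing by $n_i^s$ and passing to the limit, we get $P^{(s)}(u,E(\lambda-\lambda'))=0$, as required.

Thus $P_U(\xi,y/y')=0$ for any two marks $y,y'$ of the fiber. As a function of either $y$ or $y'$ this expression has exponents in $\mathcal M$, so it vanishes for all $y,y'\in Y_U(\lambda)$. The characters in $\Gamma\cap U^\perp$ are constant on $Y_U(\lambda)$ for the same reason. Hence $Y_U(\lambda)$ is orthogonal.

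There are only countably many subtori. Fix one, $S\subset T_U$, and put $U_1=U\cap\operatorname{Lie}S$. Let $\Lambda'$ be the set of $\lambda$ whose mark lies on an $S$-rigid component of $Y_U(\lambda)$. By (1.2), it suffices to show that if $\Lambda'\neq\emptyset$ with positive probability, then $U_1$ is exact for some thinning.

For a given fiber, let $X$ be the Zariski closure of the image in $T/S$ of the union of its $S$-rigid components. It lies in a coset of $T_U/S$. Let $X_0\subset X$ be the closed subset where $X$ is singular, or is not transverse in this coset to $U/U_1$. By (0.4), each component of $X_0$ either has too small a dimension to be transverse, or is a nowhere transverse component of $X$.

By (S), moving the compact part of $X_0$ by $E(u)$, for $u\in U$ with $|u|\le1$, sweeps out a compact null set. Since $E(U)$ is equidistributed in $(T_U)_{\rm c}$, the points of the fiber whose marks map into $X_0$ have density zero. By Lemma 1.1(i), every fiber of $\Lambda'$ therefore contains a point $\lambda$ whose mark maps into $X\setminus X_0$.

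At such a mark, (0.4) shows that the tangent space of $X$ is complementary to $(U/U_1)_{\mathbb C}$. So for some $c>0$ the image of $y(\lambda)E(\eta)$ is outside $X$ whenever $\eta\in U$ and $0<\operatorname{dist}(\eta,U_1)<c$. Keep the points of $\Lambda'$ that have this property for one fixed small $c$. Since $U$ is exact, $U_1$ is exact for this thinning. $\square$

### A generic configuration

For an irreducible complex variety $X$, we extend $d\log$ and all valuations linearly to $\mathbb C(X)^*\otimes\mathbb R$.

**Lemma 1.3.** *Let $f_1,\dots,f_n\in\mathbb C(X)^*\otimes\mathbb R$, and suppose that $\omega=d\log f_1\wedge\dots\wedge d\log f_n\ne0$. Then there is a valuation $v$ of $\mathbb C(X)$, trivial on $\mathbb C$, such that $v(f_1),\dots,v(f_n)$ are linearly independent over $\mathbb R$.*

*Proof.* After adding more functions we may assume that $n=\dim X$. We use induction on $n$, the case $n=0$ being trivial. Take $X$ smooth and projective, with the zeros and poles of all functions involved contained in a simple normal crossing divisor $\bigcup D_i$. Then $\omega$ has at most simple poles.

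Suppose that it has none. Put $\omega'=d\log f_2\wedge\dots\wedge d\log f_n$ and $u=\log|f_1|^2$. Off the divisor,
$$\omega\wedge\bar\omega=d(u\,\omega'\wedge\bar\omega).$$
Integrate against $\psi_\epsilon=\prod_i\psi(\|s_i\|^2/\epsilon)$, where the section $s_i$ defines $D_i$ and the smooth function $\psi$ equals $0$ near $0$ and $1$ near infinity. By Stokes' theorem the result is $-\int u\,\partial\psi_\epsilon\wedge\omega'\wedge\bar\omega$.

In local coordinates adapted to the divisor, $\partial\psi_\epsilon\wedge\omega'$ has logarithmic poles with uniformly bounded coefficients. The integrand is therefore $O(|u|/\prod|z_i|)$, which is integrable, and its support shrinks to the divisor. Hence $\int\omega\wedge\bar\omega=0$, a contradiction.

So $\omega$ has a pole along some $D=D_i$. After a real linear change of the $f_j$, we have $\operatorname{ord}_Df_1=1$ and $\operatorname{ord}_Df_j=0$ for $j\ge2$. The residue $\omega'|_D$ is non-zero. Compose $\operatorname{ord}_D$ with the valuation of $\mathbb C(D)$ given by induction. $\square$

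For a finite set $J\subset\mathbb R^d$ put
$$\mathcal L=\{x\in(\mathbb R^d)^J:\ x_j-x_{j'}\in U\text{ whenever }U\in\mathcal W\text{ and }j-j'\in U\}. \tag{1.3}$$

**Lemma 1.4.** *There exist a countable algebraically closed field $\mathbb F\subset\mathbb C$ over which all $\mathcal Z_U$, $U\in\mathcal W$, are defined, a valuation $v$ of $\mathbb C$ trivial on $\mathbb F$, points $y_j\in T$, and varieties $Y_{U,j}\ni y_j$ cut out by Laurent polynomials with exponents in $\mathcal M$, such that:*

*(i) each pair $(Y_{U,j},y_j)$ satisfies the conclusions of Lemma 1.2;*

*(ii) $Y_{U,j}=Y_{U,j'}$ when $j-j'\in U$;*

*(iii) the functionals $x\mapsto\sum_j\gamma_j\cdot x_j$, with $\gamma_j\in\Gamma$ and $v(\prod_j y_j^{\gamma_j})=0$, form a discrete subgroup $\mathcal N$ of $\mathcal L^*$.*

*Proof.* Let $\Theta\subset\mathcal L^*$ be the group of all functionals $\sum\gamma_j\cdot x_j$, and let $T'=\operatorname{Hom}(\Theta,\mathbb C^*)\subset T^J$. This torus contains $E(\mathcal L)$ and the diagonal.

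Take any sample satisfying Lemma 1.2 and any $(\lambda_j)\in\Lambda^J\cap\mathcal L$. Record the point $(y(\lambda_j))_j\in T'$, together with the linear spaces of polynomials that define the $Y_U(\lambda_j)$. All these records form a subset $\mathcal G$ of $T'$ times a finite union of products of Grassmannians. Let $X$ be the Zariski closure of its projection to $T'$.

Choose $x\in\mathcal L$ so that the sequence $E(nx)$ is equidistributed in $T'_{\rm c}$. Let $\pi_n$ be the probability that every ball $B(nx_j,\epsilon)$ contains a point $\lambda_j\in\Lambda$. The theorem of Furstenberg and Katznelson [FK] says that for commuting measure preserving maps $\phi_j$ and a set $\mathcal A$ of positive measure, the Cesàro means of the measures of $\bigcap_j\phi_j^{-n}\mathcal A$ have a positive lower limit. Thus $\liminf N^{-1}\sum_{n\le N}\pi_n>0$.

If $\epsilon$ is small, exactness forces such a tuple $(\lambda_j)$ to lie in $\mathcal L$. Then $(tE(nx_j))_j$ lies in the compact set
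$$(X\cap T'_{\rm c})\,E(\{\eta\in\mathcal L:|\eta_j|\le\epsilon\}).$$
By equidistribution this set has positive measure. By (S), some component of $X$ is transverse to $\mathcal L$ at a smooth point. Let $\widetilde X$ be a component of the Zariski closure of $\mathcal G$ that dominates it.

Let $\mathfrak m$ be the kernel of $\Theta\otimes\mathbb R\to\mathcal L^*$. Transversality says that the logarithmic differentials of a basis of $\mathfrak m$ have non-zero wedge product on $\widetilde X$. Lemma 1.3 gives a valuation $v$ of $\mathbb C(\widetilde X)$ that is injective on $\mathfrak m$. If $\mathcal N$ is the kernel of $v$ on $\Theta$, then $(\mathcal N\otimes\mathbb R)\cap\mathfrak m=0$. This means that $\mathcal N$ is discrete in $\mathcal L^*$.

Choose $\mathbb F$ so that $\widetilde X$ and the $\mathcal Z_U$ are defined over it, and take a complex point of $\widetilde X$ generic over $\mathbb F$. It supplies the $y_j$ and $Y_{U,j}$, and embeds $\mathbb F(\widetilde X)$ in $\mathbb C$. Restrict $v$ to this field and extend it to $\mathbb C$. This gives (iii).

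Finally, (i) and (ii) amount to countably many conditions, each constructible over $\mathbb F$, because irreducible components and dimensions of images vary constructibly in an algebraic family. Each condition holds on $\mathcal G$, hence on a dense open subset of $\widetilde X$, and hence at our generic point. $\square$

### Construction of the lattice

Choose a lattice $K_0$ that maximizes
$$\sum_{U\in\mathcal W}\operatorname{rank}(K_0\cap U). \tag{1.4}$$
In the group ring $\mathbb Q[K_0]$, let $I$ be the augmentation ideal, and let $I_U$ be the ideal generated by the elements $[k]-1$, $k\in K_0\cap U$.

**Lemma 1.5.** *There is an additive map $D:K_0\to\mathbb Q[K_0]$ with $D(k)\equiv[k]-1\pmod{I^2}$ and $D(K_0\cap U)\subset I_U$ for all $U\in\mathcal W$.*

*Proof.* In terms of generators, the requirements form a finite system of linear equations over $\mathbb Q[K_0]$. In the $I$-adic completion it is solved by $D(k)=\log[k]$. The completion is faithfully flat over the localization at $I$, so there is a solution in the localization. Multiply it by a common denominator congruent to $1$ modulo $I$. $\square$

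Write $D(k)=\sum_jD_j(k)[j]$. For $k$ in a basis of $K_0\cap U$, also express $D(k)$ as a rational combination of differences $[j]-[j']$ with $j-j'\in U$. Let $J_0\subset\mathbb R^d$ be a finite set containing all these $j$ and $j'$, the supports of all the $D(k)$, the origin, and a spanning set of each $U\in\mathcal W$.

Given a finite set $J$, apply Lemma 1.4 and color $J$ as follows. Number the components of each $Y_{U,j}$, in the same way for equal varieties, and select a component $Y$ through $y_j$. Let $a_i$ be the coefficients of the Chow form of its closure in $\mathbb P^r$. The Chow form for $y_j^{-1}Y$ has coefficients $a_iy_j^{\mu_i}$, where $\mu_i\in\Gamma$ depends only on $i$ and on the dimension and degree of $Y$. The color of $j$ records, for each $U$:

- the number of the selected component, its dimension and its degree;
- the set $A_U$ of indices $i$ at which $v(a_iy_j^{\mu_i})$ is least.

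By Bézout's theorem, the number of colors is bounded independently of $J$.

We now use Gallai's theorem [GRS] in the free abelian group generated by $J_0$. It provides a finite set $J$ such that every coloring with that many colors has a monochromatic subset $J_1=j_0+qJ_0$, with $q$ a positive integer. Take this $J$ and $J_1$.

For the color of $J_1$, let $N_U\subset\Gamma$ be generated by the differences $\mu_i-\mu_{i'}$ with $i,i'\in A_U$. If $j,j'\in J_1$ and $j-j'\in U$, then the same component is selected at $j$ and $j'$, with the same minimizing indices. Hence $v((y_j/y_{j'})^\gamma)=0$ for $\gamma\in N_U$, that is,
$$\big(x\mapsto\gamma\cdot(x_j-x_{j'})\big)\in\mathcal N. \tag{1.5}$$

As $(j,j')$ runs over these pairs, the functionals in (1.5) define a linear map from $U^*$ to a power of $\mathcal L^*$. It is injective, as one sees by evaluating at the point $x_j=j$ of $\mathcal L$. Since $\mathcal N$ is discrete, the restrictions of the elements of $N_U$ to $U$ form a discrete subgroup of $U^*$. Let $H_U$ be the identity component of
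$$\{h\in T_U:h^\gamma=1\text{ for all }\gamma\in N_U\}.$$
The discreteness just proved is equivalent to
$$\operatorname{Lie}H_U+U_{\mathbb C}=\operatorname{Lie}T_U. \tag{1.6}$$

Again since $\mathcal N$ is discrete, the points $x\in\mathcal L$ at which every element of $\mathcal N$ is rational are dense. Choose one very close to the point $x_j=j$, and put
$$\varphi(k)=q^{-1}\sum_jD_j(k)\,x_{j_0+qj},\qquad k\in K_0. \tag{1.7}$$
At $x_j=j$ this formula returns $k$, because $I^2$ annihilates affine functions. So $\varphi$ is injective and $\varphi(K_0)$ is a lattice.

For $k\in K_0\cap U$, the vector $\varphi(k)$ is a rational combination of differences $x_j-x_{j'}$ as in (1.5). Therefore $\varphi(k)\in U$, and $\gamma\cdot\varphi(k)\in\mathbb Q$ for all $\gamma\in N_U$. The maximality of (1.4) shows that $\varphi(K_0)\cap U$ has the same rank as $\varphi(K_0\cap U)$. These two groups are then equal, since $K_0\cap U$ is saturated in $K_0$.

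Let $K$ be a positive integer multiple of $\varphi(K_0)$ for which the numbers $e^{2\pi i\gamma\cdot k}$, $\gamma\in\Gamma$, $k\in K$, generate a torsion-free group. Take $k\in K\setminus\{0\}$, and put $U=U(k)$ and $H=H_U$. The closure of $E(\mathbb Zk)$ has torsion-free dual, so it is connected. For $\gamma\in N_U$ the number $E(k)^\gamma$ is a root of unity, hence equal to $1$. Together with (1.6), this proves (i).

Let $Y$ be the component selected for $U$ at $j_0$. Divide the Chow form of $y_{j_0}^{-1}Y$ by a coefficient of least valuation, and reduce it to the residue field of $v$. Embed the field generated by the reduced coefficients in $\mathbb C$, over $\mathbb F$. We obtain a non-zero form $\Phi$ supported on $A_U$. By the definition of $N_U$, the group $H$ preserves $\Phi$ up to scalars.

Every homogeneous equation over $\mathbb F$ satisfied by the Chow form of $y_{j_0}^{-1}Y$ is satisfied by $\Phi$. So $\Phi$ lies in the irreducible projective variety defined by these equations. In that variety the points generic over $\mathbb F$ are dense in the usual topology. They are the Chow forms of conjugates of $y_{j_0}^{-1}Y$ under $\operatorname{Aut}(\mathbb C/\mathbb F)$.

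Choose conjugates $Y_n$ whose Chow forms tend projectively to $\Phi$. They contain $1$ and lie in $T_U$. Conjugation preserves $\mathcal Z_U$, all subtori and all dimensions, so (ii) holds. Since the Chow variety is closed, $\Phi$ is the Chow form of the limit cycle, and (iii) holds. $\square$

## Proof of Proposition 0.3

Suppose that $F(k)\ne0$. Choose a ball $B\subset U_{\mathbb C}$ around $k$ on which $F$ has no zeros, so small that a factor $w\cdot\xi$ of $q_U$ can vanish in $B$ only if $w\cdot k=0$. By (0.2) and orthogonality,
$$\xi\in B,\quad E(\xi)\in Y_nY_n^{-1}\quad\Longrightarrow\quad q_U(\xi)=0. \tag{2.1}$$
We shall turn this into a condition on the tangent spaces of $Y_n$, and then show that $Y_n$ is not flexible at $k$.

Let $G$ be the compact connected closure of $E(\mathbb Zk)$, and $\mathfrak g$ its complexified Lie algebra. Let $Y_\infty$ be the intersection of $T$ with the support of the limit cycle. The supports of convergent cycles converge in the Hausdorff metric. So $Y_\infty$ lies in $T_U$ and contains $1$. It is $H$-invariant and has pure dimension $m=\dim Y_n$. Write $\tau(x)$ for its tangent spaces; they contain $\operatorname{Lie}H\supset\mathfrak g$.

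Fix a smooth point $x_0\in Y_\infty$. By (i) there is a subspace $\mathfrak a\subset U_{\mathbb C}$ with $\tau(x_0)\oplus\mathfrak a=\operatorname{Lie}T_U$. Let $M$ be the union of the $G$-translates of a small connected neighborhood of $x_0$ in $Y_\infty$. It is a connected complex manifold. If the neighborhood and $\epsilon$ are small, then $(x,a)\mapsto xE(a)$ is locally biholomorphic into $T_U$ for $x\in\overline M$, $a\in\mathfrak a$, $|a|\le\epsilon$, and its value lies in $Y_\infty$ only when $a=0$. This is clear near $x_0$, and extends by $G$-invariance.

Fix a large $n$ and write $Y=Y_n$. The analytic set
$$\{(x,a)\in M\times\mathfrak a:\ |a|<\epsilon,\ xE(a)\in Y\}$$
is non-empty, has pure dimension $m$, and lies in $|a|<\epsilon/2$. Its projection to $M$ is thus proper and finite. An irreducible component $C$ of it is a branched covering of $M$. Choose $x_1$ so that $C$ is unbranched over both $x_1$ and $x_1E(k)$. Let $\alpha$ and $\beta$ be holomorphic sections near these two points, respectively.

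The pairs $(x,\eta)\in M\times U_{\mathbb C}$ near $(x_1,0)$ with $xE(\eta)\in M$ form a connected manifold, because $\tau(x)+U_{\mathbb C}=\operatorname{Lie}T_U$. For such a pair put
$$\xi=k+\eta+\beta(xE(k+\eta))-\alpha(x).$$
Then $E(\xi)\in YY^{-1}$, and $\xi\in B$ if $\epsilon$ was small enough. By (2.1), one factor $w\cdot\xi$ of $q_U$ vanishes identically on this manifold. Thus $w\cdot k=0$ and
$$w\cdot\big(\eta+\beta(xE(k+\eta))-\alpha(x)\big)=0. \tag{2.2}$$

The image of $C$ under $(x,a)\mapsto(x,w\cdot a)$ is an irreducible hypersurface in $M\times\mathbb C$. By (2.2) with $\eta=0$, it shares an open piece with its translate by $E(k)$. So it is invariant under $E(k)$, and therefore under $G$. Its fibers over $M$ are finite, so $w\cdot\beta$ is locally constant on $G$-orbits. The character $w$ is also trivial on $G$. Hence
$$w\cdot(u+d\beta(u))=0 \tag{2.3}$$
for $u\in\mathfrak g$, at all points $x'$ near $x_1E(k)$. Differentiating (2.2) in $\eta$ gives (2.3) for $u\in\tau(x')\cap U_{\mathbb C}$ as well.

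At a smooth point $y=x'E(\beta(x'))$ of $Y$, the tangent vectors are $u+d\beta(u)$ with $u\in\tau(x')$. Such a vector lies in $\mathfrak g+U_{\mathbb C}$ only if $u\in\mathfrak g+(\tau(x')\cap U_{\mathbb C})$. So on a non-empty open subset of $Y$,
$$\tau_Y(y)+U_{\mathbb C}=\operatorname{Lie}T_U,\qquad w=0\ \text{ on }\ \tau_Y(y)\cap(\mathfrak g+U_{\mathbb C}). \tag{2.4}$$

Next, $\operatorname{Lie}T_{\mathbb Rk}=\mathfrak g+\mathbb Ck$. Indeed, $\mathfrak g$ is the annihilator of $\{\gamma:\gamma\cdot k\in\mathbb Z\}$, and on this group every element of $\operatorname{Lie}T_{\mathbb Rk}$ agrees with a multiple of $k$.

Pass to $T'=T_U/T_{\mathbb Rk}$. Let $Y'$ be the Zariski closure of the image of $Y$, and $\mathfrak l$ the image of $U_{\mathbb C}$. The character $w$ descends to $T'$. Choose $y$ in the open set of (2.4), outside countably many proper subvarieties, so that its image $y'$ has two properties:

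- $Y'$ is smooth at $y'$, and $Y\to Y'$ is a submersion at $y$;
- for every subtorus $S'\subset T'$, the set $Y'\cap y'S'$ has dimension $\dim Y'-\dim(Y'/S')$ at $y'$.

By (2.4), the intersection of $Y'$ with the local leaf $y'\exp(\mathfrak l)$ is a germ of a manifold $C'$, on which the character $w$ is constant, and
$$\dim C'=\dim Y'+\dim\mathfrak l-\dim T'. \tag{2.5}$$
Let $S'$ be the smallest subtorus with $C'\subset y'S'$. Then $w$ is trivial on $S'$.

Ax's theorem [Ax] states that if holomorphic germs $g_1,\dots,g_s$ are linearly independent over $\mathbb Q$ modulo constants, then $\mathbb C(g_1,\dots,g_s,e^{g_1},\dots,e^{g_s})$ has transcendence degree at least $s$ plus the generic rank of their Jacobian. Apply it on $y'^{-1}C'$ to the logarithms of a basis of characters of $S'$. These are independent by the minimality of $S'$, and their Jacobian has rank $\dim C'$. They are linear functions of a vector in $\mathfrak l\cap\operatorname{Lie}S'$, while their exponentials are the coordinates of a point of $y'^{-1}Y'\cap S'$. Hence
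$$\dim S'+\dim C'\le\dim(\mathfrak l\cap\operatorname{Lie}S')+\dim Y'-\dim(Y'/S').$$
By (2.5) this becomes
$$\dim(Y'/S')+\dim\big(\mathfrak l/(\mathfrak l\cap\operatorname{Lie}S')\big)\le\dim(T'/S').$$
This is (0.4) for the preimage $S$ of $S'$ in $T_U$. But $S$ contains $E(\mathbb Rk)$, and $w\in\mathcal E\setminus U^\perp$ is trivial on $S$. So $Y$ is not flexible at $k$, contrary to (ii). $\square$

## Proof of Theorem 0.1(b)

Let $n(x)$ be the outer normal and $ds$ the surface measure on $\partial\Omega$. By the area formula, almost every direction has finitely many preimages under the Gauss map. Since the curvature is non-zero almost everywhere, null sets of directions have null preimages. So there is a Borel set $\Sigma\subset\partial\Omega$ of full measure on which each normal direction occurs only finitely often.

Put $\varepsilon(x,\gamma)=\pm1$ if $x,x+\gamma\in\Sigma$ and $n(x+\gamma)=\pm n(x)$, and put $\varepsilon(x,\gamma)=0$ otherwise. Two $C^1$ hypersurfaces have parallel normals almost everywhere on their intersection, so $\varepsilon(x,\gamma)\neq0$ for almost all $x\in\Sigma\cap(\Sigma-\gamma)$. For each $x$, the number $m(x)$ of $\gamma$ with $\varepsilon(x,\gamma)\ne0$ is finite. It follows that $\Sigma\cap(\Sigma-\gamma)$ has positive measure for only countably many $\gamma$.

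Let $\Gamma$ now be a countable group that contains these $\gamma$ and spans $\mathbb R^d$, and from here on let $m(x)$ count only $\gamma\in\Gamma$. Define $T$, $E$, processes and marks as before. Put
$$P_x(z)=\sum_{\gamma\in\Gamma}\varepsilon(x,\gamma)z^\gamma .$$
The divergence theorem, followed by averaging over the finite classes $\{x+\gamma:\gamma\in\Gamma,\ \varepsilon(x,\gamma)\ne0\}$, gives
$$2\pi i\,\xi F(\xi)=\int_\Sigma\frac{P_x(E(\xi))}{m(x)}\,e^{2\pi ix\cdot\xi}\,n(x)\,ds(x),\qquad\xi\in\mathbb C^d. \tag{3.1}$$

Take an ergodic process and let $Q=[0,1)^d$. Define a measure $\sigma$ on $T_{\rm c}$ and a measure $\eta$ on $\mathbb R^d$ by
$$\sigma=\mathbb E\sum_{\lambda\in\Lambda\cap Q}\delta_{y(\lambda)},\qquad \eta=\mathbb E\sum_{\lambda\in\Lambda\cap Q}\ \sum_{\lambda'\in\Lambda}\delta_{\lambda'-\lambda}.$$
The measure $\eta$ is translation bounded and positive definite. Its Fourier transform $\mu$ is a symmetric positive measure, and $\mu(\{\gamma\})$ is the mean value of $e^{2\pi i\gamma\cdot\xi}$ against $\eta$; see [Hof]. By the ergodic theorem,
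$$\mu(\{\gamma\})=\iint(y'/y)^\gamma\,d\sigma(y)\,d\sigma(y'),\qquad\gamma\in\Gamma. \tag{3.2}$$

The function $\xi F(\xi)$ vanishes on the support of $\eta$. Hence $\mu*\nu=0$, where $\nu=n\,ds$. For a Borel set $B\subset\Sigma$ we have $\nu(B+\gamma)=0$ unless $\gamma\in\Gamma$, so
$$\sum_{\gamma\in\Gamma}\mu(\{\gamma\})\,\nu(B+\gamma)=0 .$$
By (3.2), this says that $\iint P_x(y'/y)\,d\sigma\,d\sigma=0$ for almost every $x$. Add this identity over the class of $x$. Since $P_{x+\gamma}(z)=\varepsilon(x,\gamma)z^{-\gamma}P_x(z)$ on that class, the integrands add up to $|P_x(y'/y)|^2$. Thus, for almost every $x$,
$$P_x(y'/y)=0\qquad\text{for all }y,y'\in\operatorname{supp}\sigma. \tag{3.3}$$

Write $\Gamma$ as an increasing union of finitely generated groups $\Gamma_l$ that span $\mathbb R^d$, with tori $T_l$. Let $X_l$ be the Zariski closure of the projection of $\operatorname{supp}\s\sigma$ to $T_l$. Let $A_l$ be the set of $\xi\in\mathbb C^d$ for which $E(\xi)$ projects into the Zariski closure of $X_lX_l^{-1}$.

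The analytic sets $A_l$ decrease, and by (3.1) and (3.3) we have $\xi F(\xi)=0$ on their intersection. Since $F(0)\ne0$, this intersection misses a small sphere around the origin. By compactness, some $A_l$ misses it too. The part of $A_l$ inside the sphere is then a compact analytic set, hence finite. So $0$ is isolated in $A_l$.

Let $Y$ be a component of $X_l$ of positive measure for the projection of $\sigma$, and let $H$ be the Zariski closure of $YY^{-1}$. The local leaf $E(\mathbb C^d)$ meets $H$ at the isolated point $1$, so $\dim H\le\dim T_l-d$.

On the other hand, $t$ is uniformly distributed in $T_{\rm c}$ by invariance, and with positive probability it projects into $(Y\cap (T_l)_{\rm c})E(\mathbb R^d)$. By (S), $\dim Y\ge\dim T_l-d$. Both $Y$ and $H$ are irreducible, so $H=Yy^{-1}$ for every $y\in Y$. Consequently $H$ is a subgroup.

The real $\xi$ for which $E(\xi)$ projects into $H$ form a discrete group $K_0$. For a typical sample all marks lie in $\operatorname{supp}\sigma$, and the points whose marks project into $Y$ form a set $\Lambda'$ of positive density. This set lies in one coset $\lambda_0+K_0$. Hence $K_0$ is a lattice.

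Let $G$ be the closure of $E(K_0)$ in $T_{\rm c}$, and $G^0$ its identity component. By equidistribution, the closure of $E(\Lambda'-\lambda_0)$ has positive Haar measure in $G$. By the Steinhaus–Weil theorem, its difference set contains an open neighborhood $O$ of the identity in $G$.

By (3.3), almost every $P_x$ vanishes on $O$. Being a trigonometric polynomial, it then vanishes on $OG^0$. This set contains an open subgroup of $G$, because $G/G^0$ is profinite. The preimage $K$ of that subgroup has finite index in $K_0$, and (3.1) gives $F=0$ on $K\setminus\{0\}$. $\square$
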